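# Reversible cellular automata on bits that are not made of gates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that in some dimension $d\le 6$ there is a reversible cellular automaton, on an alphabet whose size is a power of two, which is not a composition of block permutations and partial shifts. This remains so after adding any number of borrowed bits to each cell. Kari's block representation conjecture is thus false for bits, and so is his conjecture on direct factors of full shifts. The obstruction is a parity. Either conjecture would force certain symmetric systems on a five-dimensional Klein bottle to contain an even number of bits, and we use 2-adic Gauss sums to construct one containing an odd number.

## 1 Introduction

This paper is about whether reversible gates are universal for reversible cellular automata. Salo [Sa18] proved that on a row of bits, the translates of one gate generate every reversible gate that touches finitely many wires. If gates may also be applied in parallel along a lattice, as in [Sa22], one can ask whether they generate all reversible cellular automata, together with the shifts of individual tracks.

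Kari [Ka96] proved that they do in dimensions one and two. The same statement in all dimensions is his block representation conjecture. It is closely tied to a second conjecture of [Ka96]: every direct factor of a full shift on $\mathbb Z^k$ becomes conjugate to a full shift after passing to a finite-index subgroup.

We disprove both conjectures, using only bits (Theorem 3). For some $d\in\{3,4,5,6\}$ and some $\ell$, there is a reversible cellular automaton on $(\{0,1\}^\ell)^{\mathbb Z^d}$ with no block representation, even with borrowed bits. The proof is by contradiction, and does not determine $d$.

We study direct factors whose wires are arranged on a finely subdivided simplicial complex. In Section 3 we show that the conjectures allow such a system to be taken apart one simplex at a time. If the Klein four-group acts without a fixed point, its bits then come in pairs. Section 4 obtains direct factors from linear circuits over $\mathbb Z[1/2]$ whose gates are close to scalars. In Sections 5 and 6 we build two linear circuits, from $\mathbb Q(\sqrt{-1})$ and $\mathbb Q(\sqrt{-2})$. These fields agree at the real place, and in Section 7 we use this to bring the gates of the quotient circuit close to scalars. The resulting number of bits has the parity of $\chi(S^4)/2=1$.

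If added cells may start in prescribed states, every reversible cellular automaton can be *simulated* by block permutations [Ka99, DL01]. This does not decompose the automaton itself. Meyerovitch [Me17] showed that periodic point counts cannot tell direct factors of full shifts from full shifts.

The quantum question has a positive answer in dimension two [FH20]. Yang [Ya26] recently gave a negative answer in dimension three, for qudits of odd prime dimension. His automata do not permute classical configurations, but his invariant, a rational number modulo squares, is similar in spirit to ours.

Several ingredients are borrowed. Lemma 1 is the classical form of the pumping argument in [Ha23]. Placing a topological theory on the walls between spins is the decorated domain wall construction of [CLV14]. Our quadratic forms are nondegenerate versions of those of Ranicki and Sullivan [RS76], and our linear gates come from the Weil representation [We64].

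## 2 Definitions

Throughout, $R=\mathbb Z[1/2]$. An alphabet is *dyadic* if its size is one of $1,2,4,\dots$. A map between closed subsets of full shifts on $\mathbb Z^d$ is *periodic* if it is continuous and equivariant under a finite-index subgroup of the shifts.

A *block permutation* cuts $\mathbb Z^d$ along a grid into equal boxes, and applies the same permutation to the contents of each. A point of $(\{0,1\}^\ell)^{\mathbb Z^d}$ puts a bit on each element of $\mathbb Z^d\times\{1,\dots,\ell\}$. A *wire permutation* is a periodic map that permutes these positions. Partial shifts are examples.

A periodic homeomorphism $f$ of $(\{0,1\}^\ell)^{\mathbb Z^d}$ has a *block representation* if, for some $\ell'$, the map $f\times\mathrm{id}$ on $(\{0,1\}^{\ell+\ell'})^{\mathbb Z^d}$ is a composition of block permutations and wire permutations. Grouping cells into boxes turns $f$ into a reversible cellular automaton on a dyadic alphabet, and a block representation of that automaton gives one of $f$.

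A *free shift* is a product $\prod_{x\in\mathbb Z^k}A_x$ of dyadic alphabets depending periodically on $x$. A set $Y$ is a *direct factor* if, for some $Y'$, there is a periodic homeomorphism from a free shift onto $Y\times Y'$. It is *stably trivial* if $Y'$ can be taken free.

**Lemma 1.** *If every reversible cellular automaton on $\mathbb Z^{k+1}$ with a dyadic alphabet has a block representation, then every direct factor on $\mathbb Z^k$ is stably trivial.*

*Proof.* Enlarging $Y'$, assume $Y\times Y'\cong X$ for a dyadic full shift $X$. View $X^{\mathbb Z}$ as a full shift on $\mathbb Z^{k+1}$, made of sheets. Let $f$ move the $Y$-component of each sheet to the next sheet. Absorbing the borrowed bits into $Y'$, we may assume that $f$ is a composition of block permutations and wire permutations.

A *truncation* of a map is a bijection $X^{\mathbb Z}\times F\to X^{\mathbb Z}\times F'$ that agrees with the map on all high sheets and with the identity on all low sheets. Here $F,F'$ are free shifts on $\mathbb Z^k$, placed at sheet $0$. We require the bijection and its inverse to have bounded radius and to be periodic along $\mathbb Z^k$.

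A block permutation is truncated by omitting the blocks that meet negative sheets. A wire permutation is truncated by moving only the bits in nonnegative sheets; the collisions and vacancies form periodic sets near sheet $0$, and are handled by $F'$ and $F$. Truncations can be composed, so $f$ has a truncation $g$.

There is also a bijection $f^+:X^{\mathbb Z}\times Y\to X^{\mathbb Z}$, which moves the $Y$-components of the nonnegative sheets up and puts the extra point of $Y$ in sheet $0$. The map
$$((f^+)^{-1}\times\mathrm{id})\circ g:X^{\mathbb Z}\times F\to X^{\mathbb Z}\times Y\times F'$$
changes no sheet outside some interval $[-a,a]$. Restricting to configurations that vanish outside this interval gives $X^{[-a,a]}\times F\cong X^{[-a,a]}\times Y\times F'$. ∎

## 3 How to get an even number of bits

Let $U$ be a finite simplicial complex with vertex set $\mathcal V$. Its *sites* at scale $N$ are
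$$U_N=\{x\in\mathbb N^{\mathcal V}: \textstyle\sum_v x_v=N,\ \operatorname{supp}x\text{ is a simplex of }U\},$$
with the $\ell^\infty$ metric. All objects below are families indexed by $N$. Here $N$ runs over the multiples of some number, which we increase when convenient. *Bounded* means bounded independently of $N$.

The *$r$-type* of a site $x$ is $(\min(x_v,r),\ x_v\bmod r)_{v\in\mathcal V}$. Data attached to the sites are *regular* if, for some $r$, the data at $x$, written in coordinates centred at $x$, depend only on the $r$-type of $x$. For a suitable multiple $r'$ of $r$, the $r'$-type of $x$ determines the nearby sites and their $r$-types. Thus local constructions preserve regularity.

**Definition 1.** A *system* $Y$ is a family of sets $Y_N\subset A^{U_N}$, with $A$ finite. An *isomorphism* is a family of bijections which, along with their inverses, are given by regular local rules of bounded radius. A system is *free* if it is a product $\prod_xA_x$ of a regular family of dyadic alphabets. It is *invertible* if its product with some system is isomorphic to a free one.

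For invertible $Y$, the number $\operatorname{bits}(Y_N)=\log_2|Y_N|$ is an integer. We say $Y$ *lives on* a subcomplex $L$ if all points of $Y_N$ agree outside a bounded neighbourhood of $L_N$. If a group acts on $U$, we call $Y$ *invariant* if it is preserved by the action on sites combined with some action on $A$.

**Lemma 2.** *Let $Y$ be invertible and live on $L$.*

1. *There is an isomorphism $\Phi:F\to Y\times Y'$ with $F$ free, such that $F$ and $Y'$ live on $L$.*
2. *For some bounded $\rho$, every configuration that agrees on each $\rho$-ball with some point of $Y_N$ is in $Y_N$.*

*Proof.* Take any isomorphism $\Phi:z\mapsto(y,y')$ from a free system. Outside a bounded neighbourhood of $L_N$, the symbols of $z$ depend only on $y'$. Requiring these symbols to be $0$ restricts only $y'$, which proves (1).

For (2), let $y$ be such a configuration. Fix $y'\in Y'_N$ and apply the local rule of $\Phi^{-1}$ to $(y,y')$, obtaining $z$. The identity $\Phi(z)=(y,y')$ can be checked locally, so it holds. ∎

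In particular, if $L$ is a disjoint union of subcomplexes, then $Y$ is the product of its restrictions to their neighbourhoods, and these are invertible.

**Lemma 3.** *Suppose all direct factors on $\mathbb Z^k$ are stably trivial, where $k\ge1$. Let a finite group $H$ act simplicially on $U$, and let $Y$ be an invertible invariant system living on an invariant subcomplex $L$. Let $\tau$ be a maximal simplex of $L$, of dimension $k$, with trivial stabilizer. Then there is an invertible invariant system $\tilde Y$ living on $L\setminus H\tau$ with*
$$\operatorname{bits}(\tilde Y_N)\equiv\operatorname{bits}(Y_N)\pmod{|H|}.$$

*Proof.* Take $\Phi$ from Lemma 2. Away from $L$ all three systems are constant, so we can forget those sites.

Call a site near $\tau_N$ *deep* if all its coordinates $x_v$, $v\in\tau$, exceed a large constant. Record $k$ of these coordinates, together with the coordinates outside $\tau$, which range over a finite set $T$. This identifies the deep sites with a part of $\mathbb Z^k\times T$, on which the type is periodic. Regarding $T$ as part of the alphabet, the local rule of $\Phi$ defines a periodic map $\Phi_\tau$ on a free shift over $\mathbb Z^k$.

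For large $N$, any finite window can be moved by a period into the deep part. There the patterns of the image of $\Phi_\tau$ are exactly those of $Y_N\times Y'_N$. Hence the image is a product $Y_\tau\times Y'_\tau$, and the local rule of $\Phi^{-1}$ inverts $\Phi_\tau$. By assumption there is a periodic homeomorphism $\theta:Y_\tau\times F_1\to F_2$ with $F_1,F_2$ free.

Let $\hat Y$ be $Y$ with a copy of $F_1$ added over the deep part. Let $I\subset\mathbb Z^k$ consist of the points of $\tau_N$ whose $k+1$ coordinates exceed a much larger constant. For $y\in\hat Y_N$, the local rule defines $\theta(y)$ on a wide neighbourhood of $I$.

Given a pattern $c$ of $F_2$ on $I$, replace $\theta(y)|_I$ by $c$, apply $\theta^{-1}$ near $I$, and keep $y$ elsewhere. The result $y[c]$ is in $\hat Y_N$ by Lemma 2(2), and
$$\theta(y[c])|_I=c,\qquad y[\theta(y)|_I]=y,\qquad y[c][c']=y[c'].$$
So $y\mapsto(y[0],\theta(y)|_I)$ is an isomorphism from $\hat Y$ to the product of $\{y:\theta(y)|_I=0\}$ and a free system. The first factor is therefore invertible. It is constant well inside $I$, so it lives on $L\setminus\{\tau\}$.

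Transport this construction by $H$ to the other simplices of $H\tau$. The regions involved are far apart, and each changes the number of bits by the same amount. ∎

From now on $\Gamma=\{1,a,b,ab\}$ is the Klein four-group. It acts simplicially on $U$, and an element that preserves a simplex fixes it pointwise.

**Theorem 1.** *Suppose all direct factors on $\mathbb Z^k$, $1\le k\le\dim U$, are stably trivial, and no point of $U$ is fixed by all of $\Gamma$. If $Y$ is invertible and $\Gamma$-invariant, then $\operatorname{bits}(Y_N)$ is even for all sufficiently divisible $N$.*

*Proof.* If a simplex has trivial stabilizer, so does every simplex containing it. By Lemma 3 we can remove all such simplices of positive dimension, in decreasing order of dimension, without changing the parity.

Four invariant subcomplexes remain: the set of vertices with trivial stabilizer, and the fixed sets of $a$, $b$ and $ab$. They are disjoint, since any two of these involutions generate $\Gamma$. The system splits accordingly.

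On each of the four pieces some involution acts freely. Apply Lemma 3 with this involution until only vertices remain. The system is now a product over vertices, and the involution pairs up factors of equal size. ∎

## 4 How to get an odd number of bits

We will often need to schedule local operations symmetrically.

**Lemma 4.** *Let $\rho\in\mathbb N$. A regular invariant family of nonempty sets of sites of bounded diameter can be split into boundedly many regular invariant* rounds, *each consisting of* clusters *of bounded diameter at distance more than $\rho$ from each other.*

*Proof.* Take $r$ much larger than $\rho$ and the diameters. Order the $\Gamma$-orbits of $r$-types, and assign each set to the first orbit it meets. Within a round, join two sets if they are within distance $\rho$, and let the clusters be the components. An orbit has at most four types, and distinct sites of the same type are at distance at least $r$. So a cluster contains at most four sites with type in the orbit. ∎

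Fix a regular invariant family of *wires*, each occupying a bounded nonempty set of sites, with boundedly many at each site. Let $E$ be a free $R$-module. From now on a *gate* is an automorphism of $E^{\otimes W}$, where $W$ is a finite set of wires, its *support*. A *layer* is a regular invariant family of gates with disjoint supports of bounded diameter. A *circuit* is a finite sequence of layers, so it involves only finitely many different gates. By Lemma 4, the product of a regular invariant family of commuting gates with bounded supports is computed by a circuit.

For a linear map $\psi:E\to R$, write $\psi^\otimes$ for its tensor power over the wires in question. A circuit $D$ has *eigenvalue* $\lambda$ for $\psi$ if $\psi^\otimes D=\lambda\psi^\otimes$ for all $N$.

**Definition 2.** A circuit $D$ with $T$ layers is *positive* for $\psi$ if there are finite sets
$$\{\varphi\}=A_0\subset A_1\subset\dots\subset A_{2T+1}\subset\psi^{-1}(1)$$
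with the following property. For $t\le2T$, each gate of $D$ or $D^{-1}$ maps each tensor product of elements of $A_t$ to a combination of tensor products of elements of $A_{t+1}$, with coefficients in $R_{\ge0}$.

**Lemma 5.** *If $D$ is positive and has eigenvalue $1/2$ for $\psi$, then there is an invertible invariant system $Y$ with $\operatorname{bits}(Y_N)$ odd.*

*Proof.* Run $D^{-1}$, then the *reset* $v\mapsto\psi(v)\varphi$ on every wire, then $D$. Pad the layers with one-wire identities, and count identities and resets as gates.

For each gate at time $t+1$, choose a matrix $M(\alpha,\alpha')$ of coefficients as in Definition 2, where $\alpha\in A_t^W$ and $\alpha'\in A_{t+1}^W$. For identities and resets use the obvious $0$–$1$ matrices. Make the choice regular, and average over $\Gamma$ to make it invariant. Fix $n$ such that all entries $4^nM(\alpha,\alpha')$ are integers.

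A *history* labels each wire at each time $t$ by an element of $A_t$, and each gate by an integer in $[1,4^nM(\alpha,\alpha')]$, where $\alpha,\alpha'$ are the labels entering and leaving it. Recording each label at the sites it touches makes the histories an invariant system.

Call a set $J$ of gates *closed* if, with each gate, it contains all later gates sharing a wire with it. Write $D_J$ for the product of its gates. By linearity, given the labels $\alpha$ entering $J$, the number of ways to fill in $J$ is
$$4^{n|J|}\,\psi^\otimes D_J(\textstyle\bigotimes\alpha).\tag{1}$$

After the resets every wire is labelled $\varphi$. So the histories form a product $Y'\times Y$, where $Y$ is the part belonging to $D$. By (1), $|Y_N|$ is half of a power of four.

It remains to show that $Y$ is invertible. Suppose we change the gates in a bounded closed set $J$ without changing the functional $\psi^\otimes D_J$. For every $\alpha$, the count (1) changes by the same power of four. After adding bits to one side, we can therefore choose, for each $\alpha$, a bijection between old and new fillings. Doing this regularly on far-apart sets $J$ preserves the system of histories, up to isomorphism and multiplication by free systems. We make two kinds of changes, in boundedly many rounds.

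First replace the resets by identities. Let $J_0$ be the smallest closed set containing the gates of $D$ on a wire $w$. Then $D=D_{J_0}D'$, where $D'$ does not touch $w$, so
$$\psi^\otimes D_{J_0}=\tfrac12\psi^\otimes D'^{-1}.$$
This functional has $\psi$ as its tensor factor at $w$. Precomposing it with the reset at $w$ does not change it.

Then, working outwards from the middle, replace each gate of $D$ and the matching gate of $D^{-1}$ by identities. This does not change the product over a closed set containing both.

Only identities remain, and their histories form a free system. ∎

A norm on $E$ means a norm on $E\otimes\mathbb R$. Tensor powers always carry the projective norm.

**Lemma 6.** *For all $T,k,M$ there is $\varepsilon>0$ with the following property. Let $\varphi\in E$ satisfy $\psi(\varphi)=1$, and let $\|\varphi\|,\|\psi\|\le M$. Let $D$ have at most $T$ layers. Suppose each gate $h$ of $D^{\pm1}$ has at most $k$ wires, has norm at most $M$, and satisfies*
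$$\|h\varphi^\otimes-c_h\varphi^\otimes\|\le\varepsilon\quad\text{for some }c_h\in[1/M,M].$$
*Then $D$ is positive for $\psi$.*

*Proof.* Implied constants depend only on $k$ and $M$. Suppose $A_t$ lies within $\delta$ of $\varphi$, and let $\delta<\delta'\le1$. We find $A_{t+1}$ within $\delta'$ of $\varphi$, provided $\delta+\varepsilon$ is small in terms of $\delta'$. The lemma follows by choosing the radii backwards in time.

Let $z$ be the image under $h$ of a tensor product of elements of $A_t$. Then $z=c_h\varphi^\otimes+O(\delta+\varepsilon)$. So $z-\psi^\otimes(z)\varphi^\otimes$ is a finite sum of elementary tensors of total norm $O(\delta+\varepsilon)$. Their factors can be taken in $E$: approximate real factors, and expand the small remainder in a basis.

Split the factors along $E=R\varphi\oplus\ker\psi$ and rescale by signed powers of two. This gives
$$z=\psi^\otimes(z)\varphi^\otimes+\sum_it_iz_i,\qquad t_i\in R_{\ge0},\quad\sum_it_i=O((\delta+\varepsilon)\delta'^{-k}).$$
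Here each factor of $z_i$ is $\varphi$ or a vector $v\in\ker\psi$ with $\|v\|\le\delta'$, and at least one is of the second kind.

Replace each such $v$ by $\varphi\pm v$, and average over the choices of signs whose product is $+1$. The average is $\varphi^\otimes+z_i$. Therefore
$$z=\Big(\psi^\otimes(z)-\sum_it_i\Big)\varphi^\otimes+\sum_it_i(\varphi^\otimes+z_i)$$
has the required form once $\delta+\varepsilon$ is small. Add the finitely many vectors $\varphi\pm v$, for all $z$, to $A_t$. ∎

## 5 Quadratic forms on a Klein bottle

We now fix $U$. Let $S^4$ be the boundary of the cross-polytope in $\mathbb R^5$, and put
$$Z=S^4\times[0,1],\qquad U=Z/\big((x,1)\sim(-x,0)\big).$$
The gluing map reverses orientation. Let $\Gamma$ act on $S^4$ by
$$a=\operatorname{diag}(-1,-1,-1,-1,1),\qquad b=\operatorname{diag}(-1,-1,-1,1,-1).$$
This action preserves the orientation of $Z$ and has no global fixed point on $U$.

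Cut $[0,1]$ into three intervals, and triangulate $U$ by barycentric subdivision of the product cells. The vertices of each simplex then have a $\Gamma$-invariant order. The edgewise subdivision [EG00] for this order is a regular invariant triangulation with vertex set $U_N$. Our *wires* are the nonempty chains of simplices of this last triangulation, that is, the simplices of its barycentric subdivision. In particular each site is a wire.

A *spin configuration* $s$ gives each wire $w$ a sign $s_w=\pm1$. Lift the triangulation with vertex set $U_N$ to $Z$. Give each vertex of $Z$ the spin of its site, negated if the vertex is on $S^4\times\{1\}$. Extend affinely to a function $f_s$ on $Z$. Let $Z_+$ and $Z_-$ be the subcomplexes spanned by the positive and the negative vertices.

The zero set of $f_s$ glues up to a closed PL 4-manifold $M_s\subset U$. It is oriented, because the gluing reverses both the orientation of $Z$ and the sign of $f_s$. Replacing $s$ by $-s$ reverses its orientation. Call a wire *active* if every simplex in the chain meets $M_s$. The active wires form a triangulation of $M_s$, with ordered simplices.

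**Lemma 7.** *The signature of $M_s$ is $0$, and $\chi(Z_+)=\chi(Z_-)=\chi(M_s)/2+1$.*

*Proof.* Glue two copies of $Z$, carrying $f_s$ and $-f_s$, into the orientation cover of $U$. The zero set there bounds, and is an oriented double cover of $M_s$. So twice the signature vanishes.

The compact 5-manifold $\{f_s\ge0\}\subset Z$ deformation retracts to $Z_+$, so its boundary has Euler characteristic $2\chi(Z_+)$. This boundary consists of $M_s$ cut open, and two pieces at the ends which together make up one copy of $S^4$. All cuts are along closed 3-manifolds, which have Euler characteristic $0$. Thus $2\chi(Z_+)=\chi(M_s)+2$. The same holds for $Z_-$. ∎

Call a matrix depending on $s$ *local* if its entries vanish beyond a bounded distance from the diagonal, and are given by a regular rule reading the spins within a bounded distance.

**Lemma 8.** *There is a $\Gamma$-equivariant family of symmetric matrices $Q(s)$ over $R$, indexed by the active wires, such that $Q$ and $Q^{-1}$ are local, $Q(-s)=-Q(s)$, $\det Q(s)=\pm1$, and $Q(s)$ has signature $0$.*

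*Proof.* Let $C^*$ and $C_*$ be the cochains and chains of $M_s$ over $R$, with differentials $\delta$ and $\delta^T$. Define $\beta_0:C^p\to C_{4-p}$ by
$$(\beta_0x)(y)=(-1)^{p(p-1)/2}(x\cup y)[M_s].$$
Then $\beta_0\delta+\delta^T\beta_0=0$. The transpose of $\beta_0$ is given by the same formula with the vertex order reversed. It is chain homotopic to $\beta_0$ by Steenrod's cup-1 product, which is local.

Put $\beta=(\beta_0+\beta_0^T)/2$, and form the mapping cone
$$G^k=C^k\oplus C_{5-k},\qquad\partial(x,\xi)=(\delta x,\ \beta x+\delta^T\xi).$$
A local unitriangular matrix identifies it with the cone of $\beta_0$. The map $\partial$ is self-adjoint for the pairing $\langle(x,\xi),(y,\zeta)\rangle=\zeta(x)+\xi(y)$.

*A local contraction.* We claim that a cycle of $G$ with bounded support is a boundary within a bounded neighbourhood. It is enough to check this for $\beta_0$, where we can use Poincaré duality $H^p_c(O)\cong H_{4-p}(O)$ for open sets $O\subset M_s$. If $(x,\xi)$ is a cycle, then $x$ is a cocycle whose dual bounds in a bounded union $O$ of open stars. So $x=\delta x'$ with $x'$ supported in $O$. Subtracting $\partial(x',0)$ leaves $(0,\xi')$ with $\xi'$ a cycle. In a slightly larger neighbourhood, $\xi'$ is homologous to the dual of a cocycle, so $(0,\xi')$ is a boundary there.

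For basis elements $u\in G^k$, by descending induction on $k$, choose $\eta u$ of bounded support with $\partial\eta u=u-\eta\partial u$. Making the same choice in identical local situations gives a local $\eta$ with $\partial\eta+\eta\partial=1$.

Let $\iota(x,\xi)=(x,-\xi)$, so that $\partial(-s)=\iota\partial(s)\iota$. By averaging, we can make $\eta$ self-adjoint and $\Gamma$-equivariant, with $\eta(-s)=\iota\eta(s)\iota$. Replacing $\eta$ by $\eta\partial\eta$ keeps these properties and gives $\eta^2=0$. Then $(\partial+\eta)^2=1$.

*The form.* The module $G^{\rm even}=C^0\oplus C^2\oplus C^4\oplus C_3\oplus C_1$ has one basis element per active wire. On it, put
$$Q_0(u,v)=\langle(\partial+\eta)u,v\rangle.$$
This is symmetric and local, and it has a local inverse because $(\partial+\eta)^2=1$. We have $Q_0(-s)=-\iota Q_0(s)\iota$. Multiplying the basis element of each odd-dimensional wire $w$ by $s_w$ gives a matrix $Q$ with $Q(-s)=-Q(s)$.

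Up to sign, $\det Q$ is the determinant of $\partial+\eta:G^{\rm even}\to G^{\rm odd}$. This is the torsion of $G$, which does not depend on the contraction [Mi66]. It equals the torsion of the cone of $\beta_0$. That cone is acyclic over $\mathbb Z$, so the torsion is $\pm1$.

Finally, $G^{\rm even}=\partial G^{\rm odd}\oplus\eta G^{\rm odd}$ is an orthogonal sum. On the first summand, $Q_0$ only pairs degree $2$ with degree $4$, so it has signature $0$. On the second it has the signature of the form $\langle\partial u,v\rangle$ on $G^{\rm even}$. That form pairs degree $0$ with degree $4$, and on $G^2$ it is $(\beta x)(x)+2\xi(\delta x)$. Its signature is therefore that of $\beta$ on 2-cocycles, which is $0$ by Lemma 7. ∎

## 6 Two circuits

Let $e(t_\infty,t_2)=\exp(2\pi i(t_\infty+\{t_2\}))$ on $\mathbb R\times\mathbb Q_2$, where $\{\cdot\}$ is the 2-adic fractional part. A *quadratic space* $X$ is the product of a real and a 2-adic vector space, each with a nondegenerate quadratic form. We view these as one form $q:X\to\mathbb R\times\mathbb Q_2$, and write $B(x,y)=q(x+y)-q(x)-q(y)$.

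For $j\in\{1,2\}$, define an operator $C_j(X)=P\,\mathcal F\,P'\,\Delta$ on functions of one variable $(s_w,x_w)\in\{\pm1\}\times X$ per wire, as follows.

- $P$ multiplies by $e\big(\frac12\sum Q(s)_{ww'}B(x_w,x_{w'})\big)$, the sum being over pairs of active wires.
- $\mathcal F$ applies, on each active wire $w$, the Fourier transform with kernel $e(s_wB(x_w,y))$ and self-dual measure, multiplied by $(\sqrt j)^{(-1)^{\dim w}}$.
- $P'$ is like $P$, with the matrix $s_ws_{w'}Q(s)^{-1}_{ww'}$.
- $\Delta$ multiplies by $(\pm\sqrt{-j})^{-(-1)^{\dim\sigma}}$ for each simplex $\sigma$ of $Z_\pm$.

Each of the four is the product of a regular invariant family of commuting gates with bounded supports. These gates read spins but never change them. We arrange them into layers in the same way for all $j$ and $X$.

Let $K_j=\mathbb Q_2(\sqrt{-j})$, with the norm form $q(x)=x\bar x$ and no real part. On functions on $\{\pm1\}\times K_j$, put $\Psi_j(f)=\sum_s\int f(s,x)\,dx$, where $\mathbb Z_2[\sqrt{-j}]$ has measure $1$. Call a function *real* if $f(-s,x)=\overline{f(s,x)}$.

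**Lemma 9.** *There is a free $R$-module $V_j$ such that $V_j\otimes\mathbb R$ is the space of real, locally constant, compactly supported functions on $\{\pm1\}\times K_j$, and $\Psi_j(V_j)=R$. Moreover, $C_j(K_j)$ is a circuit over $V_j$, with eigenvalue $1/j$ for $\Psi_j$.*

*Proof.* Let $R_\infty$ be $R$ with all roots of unity of 2-power order adjoined. It is a union of finite étale Galois extensions of $R$, with group $\mathbb Z_2^\times$, and $\sigma(e(t))=e(\sigma t)$ for $t\in\mathbb Q_2$.

Put $\epsilon(\sigma)=\sigma(\sqrt{-j})/\sqrt{-j}$. Then $\mathbb Z_2^\times=\{\pm1\}\times\ker\epsilon$. The kernel is isomorphic to $\mathbb Z_2$, with topological generator $5$ if $j=1$ and $3$ if $j=2$. These are the norms of $1+2\sqrt{-1}$ and $1+\sqrt{-2}$. The unit group of $\mathbb Z_2[\sqrt{-j}]$ is a pro-2 group, so we get a continuous homomorphism $\sigma\mapsto\lambda_\sigma$ into it with
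$$\lambda_{-1}=1,\qquad q(\lambda_\sigma)=\epsilon(\sigma)\sigma.$$

On locally constant, compactly supported, $R_\infty$-valued functions, define
$$(\sigma f)(s,x)=\sigma\big(f(\epsilon(\sigma)s,\lambda_\sigma^{-1}x)\big).$$
This action is semilinear with open stabilizers. Let $V_j$ be its invariants, a submodule of a free $R$-module and hence free. By Galois descent, $V_j\otimes R_\infty$ is the whole function space, and $V_j^{\otimes W}$ consists of the invariant functions of several variables. Since $\sigma=-1$ is complex conjugation, $V_j\otimes\mathbb R$ is as claimed. The functional $\Psi_j$ is equivariant, and takes the value $2$ on the indicator of $\{\pm1\}\times\mathbb Z_2[\sqrt{-j}]$. So $\Psi_j(V_j)=R$.

The self-dual measure of $\mathbb Z_2[\sqrt{-j}]$ is $1/(2\sqrt j)$. Multiplying by $\sqrt j^{\,\pm1}$ makes it a power of two, so all gates and their inverses are defined over $R_\infty$.

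Every phase and Fourier kernel has the form $e(c(s)B(x,y))$, with $c(s)\in R$ and $c(-s)=-c(s)$. The action of $\sigma$ multiplies its argument by $\sigma\epsilon(\sigma)/q(\lambda_\sigma)=1$. The gates of $\Delta$ are also invariant, since $s\mapsto-s$ exchanges $Z_+$ and $Z_-$. So all gates are defined over $V_j$.

Now fix $s$. By Weil's theorem [We64], for self-dual measures and in the sense of distributions,
$$\int e\big(\tfrac12B(Qx,x)+B(x,y)\big)\,dx=\gamma_2\,|\det Q|_2^{-1}\,e\big(-\tfrac12B(Q^{-1}y,y)\big).$$
Here $B$ is summed over the active wires, and $\gamma_2$ is the Weil index at $2$ of the rational form $Q\otimes\langle1,j\rangle$. By Weil's reciprocity law, the product of the indices over all places is $1$. At odd primes the form is unimodular, and at the real place it has signature $0$, so those indices are $1$. Hence $\gamma_2=1$. Also $|\det Q|_2=1$, and the last factor is cancelled by $P'$.

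Thus $P\mathcal FP'$ multiplies the integral over $x$ by $j^{\chi(M_s)/2}$. By Lemma 7, $\Delta$ multiplies it by $j^{-\chi(M_s)/2-1}$. The product is $1/j$, for every $s$. ∎

To compare the two circuits, we use Feichtinger's Banach space $\mathbf S_0(G)$ of continuous functions on a locally compact abelian group $G$. We need the following standard facts [Ja18].

- It contains the Schwartz–Bruhat functions densely.
- Group isomorphisms, the Fourier transform and multiplication by characters of second degree act boundedly on it.
- $\mathbf S_0(G\times G')$ is the completed projective tensor product of $\mathbf S_0(G)$ and $\mathbf S_0(G')$.
- Its norm bounds, up to a constant, the sum of the suprema of $|f|$ over a tiling by translates of a box. Poisson summation holds for all its elements.

Also, $\mathbf S_0(\mathbb R)$ is isomorphic to $\ell^1$ [FGW92]. So is $\mathbf S_0(\mathbb Q_2)$, by Fourier expansion on each coset of $\mathbb Z_2$.

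From now on let $X=\mathbb C\times\mathbb Q_2^4$, with the form $|z|^2$ on $\mathbb C$ and the split form on $\mathbb Q_2^4$. This space does not depend on $j$. Let $\mathcal B$ and $\bar V_j$ be the spaces of real functions in $\mathbf S_0(\{\pm1\}\times X)$ and $\mathbf S_0(\{\pm1\}\times K_j)$. Then $\mathcal B$ is isomorphic to real $\ell^1$, and $V_j$ is dense in $\bar V_j$. Tensor powers of these Banach spaces are understood to be completed. The gates of $C_j(X)$ and $C_j(K_j)$, and their inverses, act boundedly on them.

**Lemma 10.** *There are bounded surjections $\pi_{j,m}:\mathcal B\to\bar V_j$, $m\ge1$, whose tensor powers intertwine each gate of $C_j(X)$ with the corresponding gate of $C_j(K_j)$. As $m\to\infty$, the functionals $\Psi_j\pi_{j,m}$ converge pointwise to a positive multiple of $f\mapsto\sum_s\int_Xf$.*

*Proof.* Identify the split space $\mathbb Q_2^4$ with $K_j\times K_j$, carrying the form $B(u,v)$. In the coordinates
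$$(u,v)=\big(2^{m-1}(y+x),\ 2^{-m}(y-x)\big),$$
this form is $q(y)-q(x)$. So $X$ is the orthogonal sum of $X'=\mathbb C\times(K_j,-q)$ and $K_j$.

The ring $\Lambda=R[\sqrt{-j}]$ embeds diagonally in $X'$ as a discrete cocompact subgroup. It is its own annihilator under $e(B(\cdot,\cdot))$, since its trace form is unimodular over $R$. Summation over $\Lambda$ is a nonzero bounded functional on $\mathbf S_0(X')$. Tensoring it with the identity gives the bounded surjection
$$(\pi_{j,m}f)(s,y)=\sum_{x\in\Lambda}f\big(s,\ x,\ 2^{m-1}(y+x),\ 2^{-m}(y-x)\big).$$
It intertwines the phase gates, because $e(cB(x,x'))=1$ for $x,x'\in\Lambda$ and $c\in R$. It intertwines the Fourier gates by Poisson summation, and the gates of $\Delta$ trivially.

Substituting $y=x+2^mv$ and rescaling $\Lambda$ gives
$$\Psi_j\pi_{j,m}f=\sum_s\int_{K_j}4^{-m}\sum_{x\in\Lambda}f\big(s,\ 2^{-m}x,\ x+2^{2m-1}v,\ v\big)\,dv.$$
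The elements of $\Lambda$ in a ball of $K_j$ form a translate of a lattice in $\mathbb C$. The lattice depends only on the radius, and its covolume is inversely proportional to the measure of the ball. So the inner sum is a Riemann sum of mesh $O(2^{-m})$, and convergence holds for continuous $f$ of compact support.

The same description bounds the mass these measures give to translates of a fixed box, uniformly in $m$ and in the translate. Convergence therefore extends to $\mathcal B$. ∎

## 7 Dividing one circuit by the other

**Theorem 2.** *There is an invertible $\Gamma$-invariant system $Y$ on $U$ with $\operatorname{bits}(Y_N)$ odd.*

*Proof.* We move both circuits to one module, and rewrite their quotient so that Lemmas 6 and 5 apply. The construction depends on $m$, and all limits are as $m\to\infty$.

*The module.* Identify $\mathcal B$ with $\ell^1(\mathbb N)$, with basis $e_0,e_1,\dots$, where $e_0$ has nonzero integral. For large $m$, rescale $\pi_j=\pi_{j,m}$ so that $\Psi_j\pi_je_0=1$. Then $\Psi_1\pi_1$ and $\Psi_2\pi_2$ have the same pointwise limit, and their norms are bounded by the Banach–Steinhaus theorem.

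Give $\bar V_j$ the quotient norm from $\pi_j$. Projective tensor powers of quotient maps are quotient maps. So $\Psi_j$ and the gates of $C_j(K_j)^{\pm1}$ have norms bounded independently of $m$.

Let $E_0$ be the $R$-span of the $e_i$, and put
$$E'=E_0\oplus V_1\oplus V_2,\qquad E=E'\oplus E',$$
with the sum norms. We regard $\mathcal B$ as lying in the completion of the first copy of $E'$, and put $\varphi=e_0$.

Define $p_j:E'\to V_j$ to be the identity on $V_j$ and zero on $V_{3-j}$. Choose $p_je_i\in V_j$ within $1/m$ of $\pi_je_i$, with $\Psi_jp_je_0=1$. Then $\|p_j\|\le2$. Extend $p_j$ to $E$ by zero on the second copy, and let $\psi_j=\Psi_jp_j$.

*Lifting gates.* A *real gate* is a bounded invertible operator $g$ on $\mathcal B^{\otimes W}=\ell^1(\mathbb N^W)$. A sequence of gates $h_m$ on $E^{\otimes W}$ *converges* to $g$ if the $h_m^{\pm1}$ have bounded norms and $\|h_mz-gz\|\to0$ for all $z\in\mathcal B^{\otimes W}$. Convergence respects products, inverses and enlarging supports. A *convergent circuit* is a sequence of circuits with the same supports, regular with the same $r$, whose gates converge.

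For a real gate $g$, choose an endomorphism $g^\circ$ of $E_0^{\otimes W}$ within $1/m$ of $g$ in operator norm. This is possible on $\ell^1$, by approximating each column. Extend $g^\circ$ by zero on the other summands of $E'^{\otimes W}$. In a layer, make these choices regularly and average over $\Gamma$.

For endomorphisms $x,y$ of $E'^{\otimes W}$, consider the matrix from Whitehead's lemma,
$$\omega(x,y)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-y&1\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
It is always invertible, and equals $\operatorname{diag}(x,y)$ if $y=x^{-1}$. Let it act on the two summands of $E^{\otimes W}$ where all wires use the first copy of $E'$, or all use the second. Let it fix the other summands. Then $\omega(g^\circ,(g^{-1})^\circ)$ converges to $g$. So every layer of real gates has a convergent lift.

For a gate $g$ of $C_j(X)^{\pm1}$, with corresponding gate $\bar g$ over $V_j$, we use instead
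$$g^\sharp=g^\circ+(\bar g\,p_j^\otimes-p_j^\otimes g^\circ).$$
The correction takes values in $V_j^{\otimes W}$. It has bounded norm, and norm $O(1/m)$ on $E_0^{\otimes W}$ by Lemma 10. Moreover $p_j^\otimes g^\sharp=\bar g\,p_j^\otimes$ exactly.

So the gates $\omega(g^\sharp,(g^{-1})^\sharp)$ form a circuit $\hat C_j$ converging to $C_j(X)$, with $p_j^\otimes\hat C_j=C_j(K_j)p_j^\otimes$. By Lemma 9 it has eigenvalue $1/j$ for $\psi_j$.

The one-wire gate $u(v)=v+(\psi_2-\psi_1)(v)\varphi$ is invertible, because $\psi_1(\varphi)=\psi_2(\varphi)$. It converges to the identity, and $\psi_1u=\psi_2$. Replace each gate $h$ of $\hat C_2$ by $u^\otimes h(u^{-1})^\otimes$. The limits do not change, and now
$$D=\hat C_1^{-1}\hat C_2$$
has eigenvalue $1/2$ for $\psi_1$.

*Cancelling.* Let $\mathcal C$ be the group of families of operators computed by convergent circuits. Let $\mathcal N$ consist of those computed by a convergent circuit whose gates all tend to positive scalars. Conjugating a layer of such gates by a convergent circuit gives a commuting family of such gates, with bounded supports. So $\mathcal N$ is a normal subgroup, by Lemma 4. We claim that $D\in\mathcal N$.

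Two lifts of a real layer agree modulo $\mathcal N$, so real layers define elements of $\mathcal C/\mathcal N$. These obey two rules.

1. Suppose the gates of a sequence of real layers fall, regularly and invariantly, into bounded groups with disjoint supports, and the product in each group is a positive scalar. Then the sequence is trivial. Indeed, each lifted group can be merged into one gate.
2. Two real layers whose gates commute define commuting elements. Indeed, split one layer into rounds with far-apart clusters. After lifting, the commutator of a round with the other layer has one gate per cluster, and this gate tends to the identity.

Each gate of $C_2(X)$ is the corresponding gate $g$ of $C_1(X)$ times $2^{k_g(s)/2}$, where $k_g$ is an even function of the spins in its support. By Lemma 7,
$$\sum_gk_g(s)=\chi(M_s)-\chi(Z_+)-\chi(Z_-)=-2.$$
Expand $k_g(s)=\sum_S\kappa_{g,S}\prod_{w\in S}s_w$. Only sets $S$ of even size occur, and
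$$\sum_g\kappa_{g,S}=0\quad\text{for every }S\ne\emptyset.\tag{2}$$

Split the nonempty sets $S$ that occur into rounds, with clusters much farther apart than the diameter of any gate. For a gate $g$ and a round $\rho$, let $k_{g,\rho}$ be the part of the expansion belonging to $\rho$. Let $H_{t,\rho}$ be the real layer consisting of the multiplications by $2^{k_{g,\rho}/2}$, for the gates $g$ in layer $t$ with $k_{g,\rho}\ne0$.

By rule 1, layer $t$ of $C_2(X)$ equals layer $t$ of $C_1(X)$ times $\prod_\rho H_{t,\rho}$ in $\mathcal C/\mathcal N$. No gate changes spins, so by rule 2 the $H_{t,\rho}$ can be moved freely. For each $\rho$, the product $\prod_tH_{t,\rho}$ is trivial by (2) and rule 1. This proves the claim.

Thus $D$ is computed by a circuit whose depth and supports do not depend on $m$, and whose finitely many different gates converge to positive scalars. For large $m$, Lemma 6 shows that this circuit is positive for $\psi_1$. Lemma 5 gives $Y$. ∎

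**Theorem 3.** *There is $d\in\{3,4,5,6\}$ for which both of the following hold.*

1. *Some dyadic full shift on $\mathbb Z^{d-1}$ has a direct factor which is not stably trivial. In particular, no restriction to a finite-index subgroup makes it conjugate to a full shift.*
2. *Some reversible cellular automaton on $\mathbb Z^d$, with a dyadic alphabet, has no block representation.*

*Proof.* The complex $U$ has dimension $5$, and $\Gamma$ has no global fixed point on it. By Theorems 1 and 2, for some $1\le k\le5$ there is a direct factor on $\mathbb Z^k$ that is not stably trivial. After grouping cells, it is a direct factor of a dyadic full shift in the usual sense. A full shift conjugate to it along a finite-index subgroup would be dyadic, by counting fixed points. This gives (1) with $d=k+1$.

Lemma 1 gives (2), and $d\ne2$ by Kari's theorem [Ka96]. ∎

**Remark.** Let $n$ be any even number. Lemmas 1–3 and Theorem 1 have the same proofs for alphabets whose size divides a power of $n$, with wires of prime size and with $\operatorname{bits}(Y_N)$ replaced by the 2-adic valuation of $|Y_N|$. So Theorem 3 also holds for this class of alphabets, with borrowed cells from the same class and with $d$ possibly depending on $n$.

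## 8 Questions and future work

We do not know which of the four dimensions occur in Theorem 3. We expect the factor that $Y$ induces on a top-dimensional simplex of $U$ to be nontrivial already, which would give $d=6$. Our argument does not exclude that the first failure happens on a smaller simplex. Does the conjecture fail for bits in infinitely many dimensions?

Spreading the $\ell$ bits of a cell along a row turns our automaton into a homeomorphism of $\{0,1\}^{\mathbb Z^d}$ which commutes with a finite-index subgroup of the shifts and has no block representation. Can one make it commute with all shifts?

The construction uses two imaginary quadratic fields that are unramified outside $2$. For an odd prime $p$ there is at most one that is unramified outside $p$. We leave open what happens for alphabets whose size is a power of $p$.

Finally, having a block representation is semidecidable, by trying all compositions. We do not know whether it is decidable.
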